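\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\YY}{\mathbf Y}

\begin{document}
\title{The Kobayashi Pseudodistance of a Log Terminal Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the Kobayashi pseudodistance is a bimeromorphic invariant
of complex spaces with kawamata log terminal singularities. More generally, it is
unchanged by any projective fibration with rationally connected general fibre over such a
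space.
\end{abstract}

\maketitle
\pagestyle{plain}

\section{Introduction}\label{s_intro}

The Kobayashi pseudodistance of a complex manifold is a bimeromorphic invariant, and it is
expected to be governed by the canonical class. The models on which the canonical class is
best understood are singular, however, and for singular spaces the invariance fails
completely: the pseudodistance of a projective cone vanishes, whatever the base. The
question whether log terminal singularities are harmless in this respect is raised by
Kamenova and Lehn in their work on singular symplectic varieties \cite{KL}. In this paper
we show that they are. In particular:

\textit{If $(X,\Delta)$ is a kawamata log terminal pair and $g\colon Y\to X$ is a
resolution, then $d_Y(y,y')=d_X(g(y),g(y'))$ for all points $y$ and $y'$ of $Y$.}

Here $X$ is a complex analytic space, which need not be compact, K\"ahler or algebraic.
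To state the results in full, we recall:

\begin{definition}\label{d_kob} Let $X$ be a connected complex space, and let $\rho$ be the
Poincar\'e distance on the unit disc $\D$. A \textbf{chain} from $x$ to $x'$ consists of
points $x=x_0,x_1,\dots,x_k=x'$, its \textbf{nodes}, together with holomorphic maps
$\phi_i\colon\D\to X$ and non-zero points $t_i\in\D$, such that $\phi_i(0)=x_{i-1}$ and
$\phi_i(t_i)=x_i$. Its \textbf{length} is $\sum\rho(0,t_i)$. The \textbf{Kobayashi
pseudodistance} $d_X(x,x')$ is the infimum of these lengths. The \textbf{Kobayashi
quotient} of $X$ is the metric space obtained by identifying points at distance zero.
\end{definition}

Our main result is the following.

\begin{theorem}\label{t_main} Let $(X,\Delta)$ be a kawamata log terminal pair and let
$f\colon Y\to X$ be a proper surjective morphism, where $Y$ is an irreducible and reduced
complex space. Suppose either that $f$ is bimeromorphic, or that $f$ is projective and its
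general fibre is rationally connected.

Then $d_Y(y,y')=d_X(f(y),f(y'))$ for all points $y$ and $y'$ of $Y$.
\end{theorem}

No assumption is made on the singularities of $Y$. The assumption on $X$ cannot be relaxed
to log canonical or to rational singularities, see \S\ref{s_examples}.

When $X$ is smooth, the bimeromorphic case of \eqref{t_main} is classical, see Campbell and
Ogawa \cite{CO}. For rationally connected fibrations of projective manifolds the result is
due to Campana \cite[\S9]{Campana}. His proof combines the theorem of Graber, Harris and
Starr \cite{GHS} with the approximation of holomorphic discs by algebraic curves, as in
\cite{DLS}.

The first consequence of \eqref{t_main} is a Schwarz lemma for meromorphic maps:

\begin{corollary}\label{c_mero} Let $(X,\Delta)$ be a kawamata log terminal pair and let
$h\colon X\dashrightarrow Z$ be a meromorphic map to a connected complex space.

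If $(x,z)$ and $(x',z')$ belong to the graph of $h$, then $d_Z(z,z')\leq d_X(x,x')$.
\end{corollary}

The next one says, in particular, that the pseudodistance may be computed at any step of a
minimal model program:

\begin{corollary}\label{c_bir} Let $(X,\Delta)$ and $(X',\Delta')$ be compact kawamata log
terminal pairs, where $X$ and $X'$ are bimeromorphic.

Then the Kobayashi quotients of $X$ and $X'$ are isometric. In particular $d_X$ vanishes
identically if and only if $d_{X'}$ does.
\end{corollary}

Campana's theorem extends to the singular case:

\begin{corollary}\label{c_mrc} Let $(X,\Delta)$ be a projective kawamata log terminal pair,
and let $Z$ be a smooth projective model of the base of the maximal rationally connected
fibration of a resolution of $X$.

Then the Kobayashi quotients of $X$ and $Z$ are isometric.
\end{corollary}

Finally we extend Royden's integral formula \cite{Royden71}. If $v$ is a tangent vector at
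a smooth point of $X$, let $F_X(v)$ be the infimum of those $r>0$ for which there is a
holomorphic map $\phi\colon\D\to X$ with $r\phi'(0)=v$.

\begin{corollary}\label{c_royden} Let $(X,\Delta)$ be a kawamata log terminal pair and let
$x$ and $x'$ be smooth points of $X$.

Then
$$
d_X(x,x')=\inf_\gamma\int_0^1F_X(\gamma'(t))\,dt,
$$
where $\gamma$ runs over the piecewise $C^1$ paths from $x$ to $x'$ in the smooth locus of
$X$.
\end{corollary}

Let us outline the proof of \eqref{t_main} when $f$ is a resolution. We have to lift chains
from $X$ to $Y$. The fibres of $f$ are rationally chain connected, by a theorem of Hacon
and M\textsuperscript{c}Kernan \cite{HM}, which Fujino \cite{Fujino26} has extended to
complex spaces. So it costs nothing to move inside a fibre. The real problem is to lift a
disc which lies entirely in the singular locus.

We do this in two steps. In \S\ref{s_lift} we perturb the boundary along the graph of the
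disc until there is exactly one divisor of log discrepancy zero. This divisor is fibred
over the disc, with rationally connected general fibre. The device is the one used in
\cite{HM} to find sections over algebraic curves, see also \cite{HX}, and we use it in the
form given by Xu \cite[Lemma 1]{Xu}. It remains to find a section. Our family is only
analytic, so that \cite{GHS} gives nothing more than local sections. Nor may we replace the
family by a nearby algebraic one, since the section has to lie in $Y$. In
\S\ref{s_sections} we glue the local sections, two at a time. We join two sections by a
rational curve over the overlap of their domains, and we make this curve a tooth of a comb
which is defined over the whole of the first domain. After smoothing the comb, Runge's
theorem moves the first section so close to the second that the two can be glued.

\section{Notation and conventions}\label{s_notation}

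Complex spaces are Hausdorff and second countable. A proper morphism is called
\textit{projective} if it has a relatively ample line bundle over every relatively compact
open subset of the base. A \textit{general} point is one outside a suitable proper closed
analytic subset. Rationally connected varieties are projective and irreducible. A
\textit{closed disc} in $X$ is a holomorphic map to $X$ from a neighbourhood of
$\overline\D$. Replacing $\phi_i(t)$ by $\phi_i(rt)$, with $r<1$ close to $1$, we see that
it is enough to use closed discs in \eqref{d_kob}. The pseudodistance is continuous, it is
decreased by holomorphic maps, and it vanishes on $\PP^1$ and on elliptic curves; see
\cite[Chapter 3]{Kobayashi}.

A \textit{pair} $(X,\Delta)$ consists of a connected normal complex space $X$ and an
effective $\Q$-divisor $\Delta$ on $X$, such that $K_X+\Delta$ is locally $\Q$-Cartier.
Log discrepancies are defined as in the algebraic case. The pair is \textit{kawamata log
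terminal} if they are all positive, and \textit{purely log terminal} if those of
exceptional divisors are positive. A subscript, as in $\Delta_V$, denotes the strict
transform on the model $V$. We use resolution of singularities, the negativity lemma and
adjunction for complex spaces without further comment.

We need the following results.

\begin{theorem}\label{t_rc} Let $V$ be a smooth projective variety over a field $F$ of
characteristic zero, which is geometrically rationally connected.
\begin{enumerate}
\item Given two points of $V(\overline F)$, there is a morphism
$\psi\colon\PP^1\to V_{\overline F}$ which sends $0$ and $\infty$ to these points and is
free, that is, $\psi^*T_V$ is globally generated \cite[IV.3.9]{Kollar96}.
\item If $F=\C((t))$, then $V(F)$ is non-empty \cite{GHS}, \cite[Th\'eor\`eme 7.5]{CT}.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t_known} The following statements hold.
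\begin{enumerate}
\item In a smooth projective family over a connected base, if one fibre is rationally
connected then all fibres are \cite[IV.3.11]{Kollar96}.
\item If $(X,\Delta)$ is a projective kawamata log terminal pair and $-(K_X+\Delta)$ is
ample, then $X$ is rationally connected \cite{Zhang}, \cite{HM}.
\item If $(X,\Delta)$ is kawamata log terminal, then any two points in a fibre of a
projective resolution of $X$ are joined by a chain of rational curves in that fibre
\cite{HM}, \cite{Fujino26}.
\item Let $\mu\colon V\to Z$ be a projective log resolution of a pair $(Z,\Delta)$, and
write $K_V+B=\mu^*(K_Z+\Delta)$. Then the union of the components of $B$ of coefficient at
least one has connected intersection with every fibre of $\mu$ \cite[17.4]{Kollar92}.
\item Let $V\to Z$ be a projective bimeromorphic morphism of normal complex spaces and let
$(V,\Theta)$ be kawamata log terminal. Then over a neighbourhood of any point of $Z$ there
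is a log canonical model $V\dashrightarrow W$. That is, this map extracts no divisors,
$K_W+\Theta_W$ is ample over $Z$, and every log discrepancy of $(W,\Theta_W)$ is at least
the corresponding log discrepancy of $(V,\Theta)$ \cite{Fujino22}.
\end{enumerate}
\end{theorem}

\section{Some examples}\label{s_examples}

There are two ways for \eqref{t_main} to fail if the singularities are worse than log
terminal. They correspond to the two things we have to prove.

First, the fibres of a resolution may have positive diameter. Let $S$ be a fake projective
plane, and let $X$ be the projective cone over a sufficiently positive embedding of $S$.
As $H^i(S,\OO_S(m))=0$ for $i>0$ and $m\geq0$, the singularity of $X$ is rational. Every
point is joined to the vertex by a line, so that $d_X=0$. The blow up $Y$ of the vertex is
a $\PP^1$-bundle over $S$. Since $S$ is a quotient of the ball, $d_Y$ separates the points
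of the exceptional divisor.

Second, even if all fibres have diameter zero, discs need not lift. Let $C$ be a curve of
genus two and let $T$ be an elliptic curve. Let $S$ be the quotient of $C\times T$ by the
involution which is hyperelliptic on $C$ and a translation of order two on $T$. The map
$C\times T\to S$ is \'etale, and so $d_S$ separates any two fibres of the elliptic
fibration $p\colon S\to\PP^1$. This fibration has six double fibres, and
$K_S\sim_\Q p^*\OO(1)$.

Let $A$ be an ample line bundle on $S$ and let $q\colon Y=\PP(\OO_S\oplus A)\to S$ be the
associated $\PP^1$-bundle, with negative section $S_0$ and positive section $S_\infty$.
The semiample divisor $S_\infty+q^*K_S$ defines a birational morphism $g\colon Y\to X$,
which contracts $S_0$ onto $\PP^1$. Both $S_\infty$ and $q^*K_S$ descend to $\Q$-Cartier
divisor classes on $X$, and
$$
K_Y+S_0\sim q^*K_S-S_\infty.
$$
Thus $K_Y+S_0=g^*K_X$, and $X$ is a log canonical threefold. The fibres of $g$ are points
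and elliptic curves. Now $d_X=0$, since every ruling meets the rational curve $g(S_0)$,
whereas $d_Y\neq0$. The double fibres of $p$ prevent us from lifting large discs in
$g(S_0)$.

\section{Rationally connected fibrations over a disc}\label{s_sections}

In this section we prove an analytic counterpart of the main result of \cite{GHS}. The
comb which appears in the proof is the one Koll\'ar uses over local fields in
\cite{Kollar99}. The gluing follows the pattern of Cartan's attaching lemma and of field
patching, see \cite{HHK}.

\begin{theorem}\label{t_section} Let $\Omega\subset\C$ be an open disc and let
$\pi\colon Y\to\Omega$ be a projective morphism. Suppose that outside a discrete subset of
$\Omega$ the morphism $\pi$ is smooth, with rationally connected fibres.

Then $\pi$ has a holomorphic section over a neighbourhood of any compact subset of
$\Omega$.
\end{theorem}

We fix notation for the rest of the section. By the Riemann mapping theorem we may take
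$\Omega$ to be an open square, with coordinate $t$. A \textit{rectangle} is compact, with
sides parallel to the axes. If $K$ is a rectangle, then $\OO(K)$ is the ring of germs of
holomorphic functions along $K$, and $\M(K)$ is its field of fractions.

Fix a rectangle $K_0\subset\Omega$ whose interior contains the given compact set. All other
rectangles will lie in the interior of $K_0$. Over a neighbourhood of $K_0$ we may embed $Y$
in $\Omega\times\PP^N$, as the zero locus of finitely many homogeneous polynomials with
coefficients in $\OO(K_0)$. These define a projective scheme $\YY$ over $\M(K_0)$.
Evaluation at a very general point of $K_0$ embeds the countable field generated by the
coefficients in $\C$, and the corresponding base change is a fibre of $\pi$. Thus $\YY$ is
smooth and geometrically rationally connected. Let $n$ be its dimension.

A point of $\YY$ whose coordinates are meromorphic on a connected open set defines a
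holomorphic section of $\pi$ there, by properness. In particular, sections near $K$ are the
same as points of $\YY(\M(K))$.

We start by constructing charts. Let $V$ be a smooth variety over $\M(K)$, let $v$ be a
rational point and let $z=(z_1,\dots,z_m)$ be \'etale coordinates at $v$. By the local
structure of \'etale morphisms, a neighbourhood of $v$ is an open subset of a hypersurface
$P(z,y)=0$ in $\A^{m+1}$, on which $\partial P/\partial y$ is invertible.

\begin{lemma}\label{l_chart} There are a non-zero element $e\in\OO(K)$ and a function
$y(t,\xi)$, holomorphic near $K\times\{0\}\subset\C\times\C^m$, such that $y(t,0)=0$ and
$$
c(t,\xi)=v(t)+\bigl(e(t)\xi,\,y(t,\xi)\bigr)
$$
satisfies the equation $P=0$.
\end{lemma}
\begin{proof} Translate $v$ to the origin, and clear denominators so that $P$ has
coefficients in $\OO(K)$. Let $e_0=\partial P/\partial y(0,0)$. The polynomial
$e_0^{-2}P(e_0^2\xi,e_0y_1)$ has coefficients in $\OO(K)$ and no constant term, and the
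coefficient of $y_1$ is $1$. By the implicit function theorem it has a root $y_1(t,\xi)$,
holomorphic near $K\times\{0\}$, which vanishes for $\xi=0$. Set $e=e_0^2$ and $y=e_0y_1$.
\end{proof}

We call $c$ a \textit{chart} at $v$. If $\xi(t)$ is holomorphic and small, then
$c(t,\xi(t))$ is a point of the hypersurface with meromorphic coordinates. It belongs to
our open subset as soon as it does so for one value of $t$.

\begin{lemma}\label{l_alg} If $\YY$ has a point over $\M(K)$, then it has such a point
which is algebraic over $\M(K_0)$.
\end{lemma}
\begin{proof} Let $v$ be a point. Choose $z$ and $P$ over $\M(K_0)$, and let $c$ be a chart
at $v$. Write $e=qu$, where $q$ is a polynomial in $t$ and $u$ is a unit of $\OO(K)$.
Subtracting principal parts, write $z(v)/q=r+k$, where $r\in\C(t)^n$ and $k\in\OO(K)^n$.
By Runge's theorem there is a vector $p\in\C[t]^n$ as close as we like to $k$ on $K$. Then
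$\xi=(p-k)/u$ is small, so that $v'=c(t,\xi(t))$ is a point of $\YY$ at which $z$ is
\'etale. As $z(v')=q(r+p)$ belongs to $\C(t)^n$, the point $v'$ is algebraic over
$\M(K_0)$.
\end{proof}

Now consider two overlapping rectangles
$$
K_1=[a,\beta]\times J\qquad\text{and}\qquad K_2=[\alpha,b]\times J,
\qquad\text{where } a<\alpha<\beta<b.
$$
Let $K_{12}$ be their intersection and let $U_1$, $U_2$ and $U_{12}$ be the interiors of
$K_1$, $K_2$ and $K_{12}$. Let $\mathbb B$ be the open unit ball in $\C^n$.

\begin{lemma}\label{l_split} There is a constant $\delta>0$ with the following property.
If $g\colon U_{12}\times\mathbb B\to\C^n$ is holomorphic and $|g|\leq\delta$, then there
are holomorphic maps $w_i\colon U_i\to\mathbb B$ such that
$$
w_2(t)=w_1(t)+g(t,w_1(t))\qquad\text{for all } t\in U_{12}.
$$
\end{lemma}
\begin{proof} Let $\chi$ be a smooth function of the real part of $t$, which is $0$ near
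$[a,\alpha]$ and $1$ near $[\beta,b]$. Given a bounded holomorphic map
$h\colon U_{12}\to\C^n$, let $\hat h$ be the Cauchy transform of
$h\,\partial\chi/\partial\bar t$, extended by zero. Then
$$
T_1h=\hat h-\chi h\qquad\text{and}\qquad T_2h=\hat h+(1-\chi)h
$$
are holomorphic on $U_1$ and $U_2$ respectively, and $T_2h-T_1h=h$. The linear operators
$T_i$ are bounded in the supremum norm, say by $C$.

Set $\delta=1/(4C)$. By the Cauchy estimates, $g(t,\cdot)$ has Lipschitz constant at most
$2\delta$ on the ball of radius $1/2$. Hence $h\mapsto g(t,T_1h)$ is a contraction of the
set $\{\|h\|\leq\delta\}$. If $h$ is its fixed point, take $w_i=T_ih$.
\end{proof}

\begin{lemma}\label{l_glue} If $\pi$ has sections $s_1$ near $K_1$ and $s_2$ near $K_2$,
then it has a section over $U_1\cup U_2$.
\end{lemma}
\begin{proof} We are free to replace $[\alpha,\beta]$ by a smaller interval, since this
does not change $U_1\cup U_2$. We call this \textit{narrowing}. By narrowing we can make
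$K_{12}$ avoid any finite set. In particular, after narrowing, finitely many given
varieties and morphisms over $\M(K_{12})$ are defined over $\OO(K_{12})$, and so they give
complex spaces and holomorphic maps over a neighbourhood of $K_{12}$. Let $F=\M(K_1)$, for
the original rectangle $K_1$. It remains a subfield of $\M(K_1)$ and of $\M(K_{12})$ after
narrowing.

By \eqref{l_alg} we may assume that $s_2$, regarded as a point over $\M(K_{12})$, is
algebraic over $F$. By (1) of \eqref{t_rc} there are a finite extension $L$ of the field
$F(s_2)\subset\M(K_{12})$ and a free morphism
$$
\psi\colon\PP^1_L\to\YY_L,\qquad\psi(0)=s_1,\quad\psi(\infty)=s_2.
$$
Write $L=F(\lambda)$. After narrowing, the minimal polynomial of $\lambda$ over $F(s_2)$
has holomorphic coefficients and nowhere zero discriminant on $K_{12}$. As $K_{12}$ is
simply connected, it has a root in $\OO(K_{12})$. Thus we may assume that
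$L\subset\M(K_{12})$ and that $\lambda\in\OO(K_{12})$.

We now construct a comb over $F$. Let $u$ and $\tau$ be coordinates on the two factors of
$\PP^1_F\times\A^1_F$, and let $\mathcal S$ be the blow up of the closed point
$(u,\tau)=(\lambda,0)$. The fibres of $\mathcal S\to\A^1$ over $\tau\neq0$ are copies of
$\PP^1$, with coordinate $u$. The fibre $C$ over $\tau=0$ is the union of a handle
$\PP^1_F$ and the exceptional curve $\PP^1_L$. In the coordinate $\tau/(u-\lambda)$ the
exceptional curve meets the handle at $0$. The strict transform of $u=\lambda$ is a section
$\sigma$ of $\mathcal S\to\A^1$, defined over $L$, which meets the exceptional curve at
$\infty$.

Define an $F$-morphism $\gamma\colon C\to\YY_F$, by taking the constant map to $s_1$ on the
handle and $\psi$ on the exceptional curve. Over $\overline F$, the curve $C$ is a comb
whose teeth are mapped by the conjugates of $\psi$. The bundle $\gamma^*T_\YY$ is trivial
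on the handle and globally generated on each tooth. Hence it is globally generated, and
$H^1(C,\gamma^*T_\YY)=0$. It follows that the $F$-scheme
$$
H=\operatorname{Hom}_{\A^1}(\mathcal S,\YY_F\times\A^1)
$$
is smooth over $\A^1$ at $\gamma$, see \cite[II.1.7]{Kollar96}. Evaluation along $\sigma$
defines a morphism $\operatorname{ev}\colon H_L\to\YY_L$, which sends $\gamma$ to $s_2$. Its
differential is surjective on $H^0(C,\gamma^*T_\YY)\otimes_FL$, the tangent space to the
fibre $\tau=0$.

Choose \'etale coordinates $(\tau,z_1,\dots,z_m)$ on $H$ at $\gamma$, and let
$c_1(t,\epsilon,\xi)$ be a chart at $\gamma$ over $K_1$, where $\epsilon\in\C$ and
$\xi\in\C^m$. On this chart $\tau=e(t)\epsilon$. Let $c_2(t,w)$ be a chart of $\YY$ at
$s_2$ over $K_2$. After narrowing, $e$ has no zeroes on $K_{12}$, both charts are
holomorphic near $K_{12}\times\{0\}$, and $c_2$ identifies a neighbourhood of
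$K_{12}\times\{0\}$ with a neighbourhood of $s_2(K_{12})$ in $Y$. So there is a map $\Theta$
to $\C^n$, holomorphic near $K_{12}\times\{0\}$, such that
$$
\operatorname{ev}\bigl(c_1(t,\epsilon,\xi)\bigr)=c_2\bigl(t,\Theta(t,\epsilon,\xi)\bigr)
\qquad\text{and}\qquad\Theta(t,0,0)=0.
$$
The matrix $A(t)=\partial\Theta/\partial\xi\,(t,0,0)$ has rank $n$ for general $t$.
Narrowing one last time, we may assume that it has a right inverse over $\OO(K_{12})$.

The rectangles are now fixed. Let $\delta$ be the constant given by \eqref{l_split}. We
make four choices, in order.

First, by Runge's theorem, pick a matrix of polynomials $Q(t)$ such that
$\|AQ-I\|<\delta/4$ on $K_{12}$.

Second, pick $\eta>0$ so small that, whenever $|w|\leq1$, the point $(t,0,\eta Q(t)w)$ is in
the domain of $c_1$ for $t\in K_1$, the point $(t,\eta w)$ is in the domain of $c_2$ for
$t\in K_2$, and
$$
\bigl|\eta^{-1}\Theta(t,0,\eta Q(t)w)-w\bigr|<\delta/2\qquad\text{for } t\in K_{12}.
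$$

Third, pick a constant $\epsilon\neq0$ so small that these statements continue to hold with
$\epsilon$ in place of the middle argument $0$. For $t\in K_{12}$ we have
$\tau=e(t)\epsilon\neq0$. Thus $c_1(t,\epsilon,\eta Q(t)w)$ is a map
$\Psi_{t,w}\colon\PP^1\to\pi^{-1}(t)$, which depends holomorphically on $t$ and $w$, and
$$
\Psi_{t,w}(\lambda(t))=c_2\bigl(t,\Theta(t,\epsilon,\eta Q(t)w)\bigr).
$$

Fourth, pick a polynomial $\ell(t)$ so close to $\lambda(t)$ on $K_{12}$ that
$$
\Psi_{t,w}(\ell(t))=c_2\bigl(t,\eta(w+g(t,w))\bigr),
$$
where $g$ is holomorphic and $|g|\leq\delta$ on $U_{12}\times\mathbb B$.

Let $w_1$ and $w_2$ be given by \eqref{l_split}. Then $c_1(t,\epsilon,\eta Q(t)w_1(t))$ is a
point of $H$ over the field of meromorphic functions on $U_1$, at which $\tau\neq0$. In
other words, it is a morphism $\PP^1\to\YY$ over this field. Its value at $u=\ell$ is a
section of $\pi$ over $U_1$. On $U_{12}$ this section agrees with the section
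$c_2(t,\eta w_2(t))$, which is defined over $U_2$.
\end{proof}

\begin{proof}[Proof of \eqref{t_section}] By (2) of \eqref{t_rc}, $\pi$ has a formal section
at every point of $K_0$. By Artin approximation \cite{Artin}, it has a holomorphic section
near every point of $K_0$.

Suppose that there is no section near some rectangle $K$. Cut $K$ into two equal halves,
either vertically or horizontally. If there were a section near each half, then
\eqref{l_glue}, applied to slight enlargements of the halves, would give a section near
$K$. So there is no section near one of the halves. Cutting alternately in the two
directions, we get a nested sequence of rectangles which shrink to a point, with no section
near any of them. This contradicts the existence of local sections.
\end{proof}

\section{Lifting discs to a resolution}\label{s_lift}

Throughout this section $(X,\Delta)$ is a kawamata log terminal pair. We fix a log
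resolution $g\colon\widetilde X\to X$, which over every relatively compact open set is a
finite sequence of blow ups, with centres lying over a subset of codimension at least two.

\begin{theorem}\label{t_lift} Every closed disc $\phi$ in $X$ lifts to a closed disc in
$\widetilde X$.
\end{theorem}

We may assume that $\dim X\geq2$. Pick an open disc $\Omega\supset\overline\D$ such that
$\phi$ is defined near $\overline\Omega$, and a relatively compact connected open set
$U\subset X$ which contains $\phi(\overline\Omega)$. Let $Z=\Omega\times U$ and let
$\Gamma\subset Z$ be the graph of $\phi$, so that $\Gamma\simeq\Omega$. We also write
$\Delta$ for its pullback to $Z$. Then $(Z,\Delta)$ is kawamata log terminal.

Blowing up $\Omega\times g^{-1}(U)$ over $\Gamma$, we get a projective log resolution
$\mu\colon V\to Z$ of $(Z,\Delta)$, on which the ideal of $\Gamma$ becomes invertible, say
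$I_\Gamma\cdot\OO_V=\OO_V(-M)$. As $\mu$ is a finite sequence of blow ups over a subset of
codimension at least two, for any $z\in Z$ there is an exceptional divisor $G_0$ on $V$ such
that $-G_0$ is ample over a neighbourhood of $z$.

Let $E_0,E_1,\dots,E_k$ be the exceptional prime divisors of $\mu$ whose images contain
$\Gamma$. Let $a_j>0$ be the log discrepancy of $E_j$ with respect to $(Z,\Delta)$. Fix a
point $z\in\Gamma$ which is not in the image of any other exceptional divisor. It is
important that the $E_j$ are defined over the whole of $\Gamma$, although the two lemmas
below are proved by working near $z$.

\begin{lemma}\label{l_tie} After relabelling, $\mu(E_0)=\Gamma$ and there is a
$\Q$-divisor $\Delta'\geq\Delta$ on a neighbourhood $Z'$ of $z$, such that
\begin{enumerate}
\item $\mu$ is a log resolution of the pair $(Z',\Delta')$, and the coefficients of
$\Delta'$ are less than one, and
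\item the log discrepancies $a_j'$ of the $E_j$ with respect to $(Z',\Delta')$ satisfy
$a_0'=0$ and $a_j'>0$ for $j>0$.
\end{enumerate}
\end{lemma}
\begin{proof} Over a neighbourhood of $z$ we have $M=\sum m_jE_j$, where $m_j>0$ exactly
when $\mu(E_j)=\Gamma$. This happens for at least one $j$. Since $-M$ is relatively free,
$-(M+\epsilon G_0)$ is ample over $z$ for every $\epsilon>0$. Ampleness is an open
condition, and so we may find a $\Q$-divisor $G=\sum b_jE_j$, arbitrarily close to $M$, such
that $-G$ is ample over $z$ and the ratios $b_j/a_j$ are distinct. The largest ratio is
then positive, and is attained at an index with $m_j>0$, which we label $0$. Rescaling $G$,
we may assume that $b_0=a_0$.

Over a small Stein neighbourhood $Z'$ of $z$, let $A$ be $1/r$ times a general member of
$|-rG|$, where $r$ is sufficiently large and divisible. As $A+G\sim_\Q0$ and $G$ is
exceptional, $\mu_*A$ is $\Q$-Cartier and $\mu^*\mu_*A=A+G$. Set $\Delta'=\Delta+\mu_*A$.
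Then (1) holds by Bertini's theorem, and (2) holds as $a'_j=a_j-b_j$.
\end{proof}

\begin{lemma}\label{l_fano} Outside a discrete subset of $\Gamma$, the morphism
$E_0\to\Gamma$ is smooth, with rationally connected fibres.
\end{lemma}
\begin{proof} Since $E_0$ is a manifold, the morphism is smooth outside a discrete set. By
(1) of \eqref{t_known} it is enough to find one smooth fibre which is rationally connected.
So we may work over $Z'$, and we may shrink $Z'$ about $z$, keeping $\Gamma\cap Z'$
connected. Let $E$ be the part of $E_0$ over $Z'$. By (4) of \eqref{t_known}, applied to
$(Z',\Delta')$, the fibres of $E\to\Gamma\cap Z'$ are connected. Thus $E$ is a prime divisor.
By \eqref{l_tie} it is the only divisor over $Z'$ whose log discrepancy with respect to
$(Z',\Delta')$ is not positive.

Pick a rational number $0<\eta<1$, less than $a_j'$ for all $j>0$, and set
$$
\Theta=\Delta'_V+(1-\eta)\sum_{j\geq0}E_j.
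$$
Then $(V,\Theta)$ is kawamata log terminal and
$$
K_V+\Theta=\mu^*(K_{Z'}+\Delta')+N,\qquad\text{where}\quad
N=\sum_{j>0}(a_j'-\eta)E_j-\eta E.
$$
Let $\nu\colon W\to Z'$ be the log canonical model, which exists by (5) of
\eqref{t_known}. Then $N_W$ is exceptional and $\nu$-ample. By the negativity lemma
$N_W\leq0$. Hence all components of the $E_j$, for $j>0$, are contracted, and
$N_W=-\eta E_W$.

Suppose that $E$ is contracted as well. Then $K_W+\Theta_W=\nu^*(K_{Z'}+\Delta')$, so that
$E$ has log discrepancy zero with respect to $(W,\Theta_W)$. This is impossible, since its
log discrepancy with respect to $(V,\Theta)$ is $\eta$. Thus $E_W$ is a prime divisor and
$-E_W$ is $\nu$-ample.

Now $K_W+\Delta'_W+E_W=\nu^*(K_{Z'}+\Delta')$ is purely log terminal. As
$\Delta\leq\Delta'$, the same is true of
$$
K_W+\Delta_W+E_W=\nu^*(K_{Z'}+\Delta)+a_0E_W,
$$
and the negative of this divisor is $\nu$-ample. By adjunction, $E_W$ is normal and carries
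a boundary $B$ such that $(E_W,B)$ is kawamata log terminal and $-(K_{E_W}+B)$ is ample over
$\Gamma\cap Z'$. By (2) of \eqref{t_known}, the general fibre of $E_W\to\Gamma\cap Z'$ is
rationally connected. It is birational to the corresponding fibre of $E$.
\end{proof}

\begin{proof}[Proof of \eqref{t_lift}] By \eqref{l_fano} and \eqref{t_section}, the
projective morphism $E_0\to\Gamma\simeq\Omega$ has a section near $\overline\D$. Its
composition with $V\to\Omega\times\widetilde X\to\widetilde X$ is a lift of $\phi$.
\end{proof}

\section{Proof of \eqref{t_main}}\label{s_proof}

Let $g\colon\widetilde X\to X$ be as in \S\ref{s_lift}.

\begin{lemma}\label{l_res} $d_{\widetilde X}(p,p')=d_X(g(p),g(p'))$ for all points $p$ and
$p'$ of $\widetilde X$.
\end{lemma}
\begin{proof} Take a chain of closed discs from $g(p)$ to $g(p')$, and lift each disc using
\eqref{t_lift}. The end of one lift and the start of the next lie in the same fibre of $g$.
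The same is true of $p$ and the start of the first lift, and of $p'$ and the end of the
last. By (3) of \eqref{t_known}, two points in the same fibre are at distance zero. Thus
$d_{\widetilde X}(p,p')$ is at most the length of the chain. The opposite inequality holds
for any holomorphic map.
\end{proof}

\begin{lemma}\label{l_nodes} Let $X^\circ\subset X$ be the complement of a proper closed
analytic subset, and let $x$ and $x'$ be points of $X^\circ$.

Then $d_X(x,x')$ is the infimum of the lengths of those chains of closed discs from $x$ to
$x'$ whose nodes all belong to $X^\circ$.
\end{lemma}
\begin{proof} By \eqref{l_res} we may replace $X$ by $\widetilde X$, and so assume that $X$
is a manifold, say of dimension $n$. Let $\phi$ be a closed disc and let $0\neq t_1\in\D$.
By Royden's extension theorem \cite{Royden74}, applied to the graph of $\phi$, there is a
holomorphic submersion $\Phi$ to $X$ from a neighbourhood of $\overline\D\times\{0\}$ in
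$\C^{n+1}$, such that $\Phi(t,0)=\phi(t)$. Compose $\Phi$ with affine linear maps
$\C\to\C^{n+1}$ close to $t\mapsto(t,0)$. In this way we get closed discs which take
prescribed values at $0$ and $t_1$, provided these are close enough to $\phi(0)$ and
$\phi(t_1)$. Since $X^\circ$ is dense, we may therefore move the intermediate nodes of any
chain of closed discs into $X^\circ$, without changing its length.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}] We only have to prove that
$d_Y(y,y')\leq d_X(f(y),f(y'))$. As a resolution of $Y$ is surjective and decreases
distances, we may assume that $Y$ is smooth. Pick $X^\circ\subset X$, the complement of a
proper closed analytic subset, over which $f$ is smooth with rationally connected fibres. In
the bimeromorphic case this means that $f$ is an isomorphism over $X^\circ$. By continuity,
we may assume that $f(y)$ and $f(y')$ belong to $X^\circ$.

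Let $\phi$ be a closed disc in $X$ with $\phi(0)\in X^\circ$. Then $\phi$ sends the
complement of a discrete set into $X^\circ$. If $f$ is bimeromorphic then $\phi$ lifts to
$Y$, by properness. If $f$ is projective then $\phi$ lifts to $Y$ by \eqref{t_section},
applied to the pullback of $f$ along $\phi$.

Now take a chain of closed discs from $f(y)$ to $f(y')$ with nodes in $X^\circ$, and lift
each of its discs. The fibres of $f$ over the nodes are rationally connected, and so they
have diameter zero. Thus $d_Y(y,y')$ is at most the length of the chain, and we conclude by
\eqref{l_nodes}.
\end{proof}

\begin{remark}\label{r_proj} Projectivity of $f$ is used only in order to apply
\eqref{t_section}. The proof says nothing about proper morphisms with rationally connected
fibres of positive dimension which are not bimeromorphic to projective morphisms.
\end{remark}

\section{Proof of Corollaries}\label{s_cor}

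\begin{proof}[Proof of \eqref{c_mero}] Let $Y\subset X\times Z$ be the graph of $h$. By the
definition of a meromorphic map, $Y\to X$ is proper and bimeromorphic. Hence
$$
d_Z(z,z')\leq d_Y\bigl((x,z),(x',z')\bigr)=d_X(x,x'),
$$
by \eqref{t_main}.
\end{proof}

\begin{proof}[Proof of \eqref{c_bir}] A morphism as in \eqref{t_main} is surjective and
preserves distances, and so it induces an isometry of Kobayashi quotients. Apply this to the
two projections from the graph of a bimeromorphic map $X\dashrightarrow X'$.
\end{proof}

\begin{proof}[Proof of \eqref{c_mrc}] Pick a projective resolution $Y\to X$ such that the
fibration $Y\to Z$ is a morphism. Its general fibre is rationally connected. Now apply
\eqref{t_main} to $Y\to X$ and to $Y\to Z$.
\end{proof}

\begin{proof}[Proof of \eqref{c_royden}] Let $Y\to X$ be a resolution which is an
isomorphism over the smooth locus. Every disc which meets the smooth locus lifts to $Y$, so
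that $F_X=F_Y$ there. By \eqref{t_main}, $d_X(x,x')=d_Y(x,x')$. By \cite{Royden71}, $F_Y$ is
upper semicontinuous and $d_Y(x,x')$ is the infimum of the $F_Y$-lengths of piecewise $C^1$
paths in $Y$ from $x$ to $x'$. The exceptional locus has real codimension at least two. So
each such path is a piecewise $C^1$ limit of paths, with the same end points, which avoid the
exceptional locus. By upper semicontinuity and Fatou's lemma, the upper limit of their
lengths is at most the length of the original path.
\end{proof}

\end{document}
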